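\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\tilde{O}}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\net}{net}
\DeclareMathOperator{\smax}{smax}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ball}{Ball}
\DeclareMathOperator{\lb}{lb}
\newcommand{\mybox}[1]{\medskip\noindent\fbox{\parbox{0.97\textwidth}{#1}}\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Nearly Optimal Multicommodity Flows in Subquadratic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show how to route $k$ source-sink demands in an undirected, capacitated graph with $m$ edges, with congestion within $1+\eps$ of the minimum, in time $O((m+k)m^{1-\delta})$. Here $\eps>0$ is any constant and $\delta=\Omega(\eps/\log^2(1/\eps))$. To our knowledge, this is the first approximation scheme for maximum concurrent flow whose running time is truly subquadratic in the size of the input. On sparse graphs with linearly many commodities, earlier schemes all take quadratic time.

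We treat long and short paths separately. Long paths meet a small random set of hubs, so their commodities can be merged into one per hub. We optimize the merged flows, together with the assignment of commodities to hubs, using Sherman's idea (FOCS 2013) of dropping flow conservation and charging for the residual with a congestion-approximator. Short paths are cut at random waypoints into pieces that can each be found in sublinear time, guided by distance estimates that are rebuilt only polylogarithmically many times.
\end{abstract}

\section{Introduction}
In the maximum concurrent flow problem we are given a connected undirected graph $G$ with $n$ vertices, $m$ edges and capacities $c_e$, along with $k$ commodities. Commodity $i$ asks for $d_i$ units of flow between two distinct vertices $s_i$ and $t_i$. We use the minimum congestion form of the problem: route all demands at once, minimizing the largest ratio between the total flow on an edge and its capacity. We assume $k\leq n^2$, and that capacities and demands are positive integers bounded by a polynomial in $m$.

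For one commodity, a $(1+\eps)$-approximation takes nearly linear time. When $k$ and $m$ are both proportional to $n$, the known algorithms take quadratic time, which amounts to one search of the whole graph for each commodity. In this paper we show that this can be avoided for every constant $\eps$.

Listing the flow of every commodity on every edge would already take $mk$ numbers, so we first fix a smaller representation. A \emph{path flow} is a list of weighted $s_i$-$t_i$ paths. Let $B$ be the matrix for which $(Bf)_v$ is the net flow out of $v$. A \emph{hub flow} at a vertex $z$ is a pair $x\in\R_{\geq0}^k$, $f\in\R^m$ with
\[ Bf=b_z(x),\qquad\text{where } b_z(x)=\sum_i x_i(\mathbf 1_{s_i}+\mathbf 1_{t_i}-2\cdot\mathbf 1_z). \]
It sends $x_i$ units to $z$ from each of $s_i$ and $t_i$. Reversing the part that starts at $t_i$ delivers $x_i$ units of commodity $i$, and all commodities together put at most $|f_e|$ on edge $e$ (see appendix \ref{app}).

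A \emph{routing} $F$ is a path flow together with some hub flows. We write $\val(F)\in\R^k$ for the amounts delivered and $\load(F)\in\R^m$ for the edge loads, counting $|f_e|$ for a hub flow. The problem is
\begin{equation}\label{problem}
\min\ \max_e\ \load(F)_e/c_e\qquad\text{s.t. }\val(F)\geq d,
\end{equation}
and we call its value $\opt$.

Throughout, $\eps$ is a constant. The notation $O$ hides factors depending on $\eps$, and $\tO$ also hides powers of $\log m$ whose exponent may depend on $\eps$. Randomized statements hold with high probability, meaning that the failure probability is below any desired inverse polynomial in $m$. We write $C$ for a sufficiently large constant.

\subsection{History}
The multiplicative weights algorithms of Garg and K\"onemann \cite{GK} and Fleischer \cite{Fleischer} solve \eqref{problem} within $1+\eps$ using $\tO(m+k)$ shortest path computations. Madry \cite{Madry} used dynamic shortest path structures to obtain time $\tO((m+k)n)$.

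Sherman \cite{Sherman13} and Kelner, Lee, Orecchia and Sidford \cite{KLOS} gave almost linear time algorithms for one commodity in undirected graphs, and Peng \cite{Peng} improved the time to $\tO(m)$. For $k$ commodities, \cite{KLOS} takes time $m^{1+o(1)}k^2$, which Sherman \cite{Sherman17} lowered to $\tO(mk)$. Haeupler, Jiang, Long, Saranurak and Wang \cite{HJLSW} obtain nearly the same work in parallel, and allow costs. The bounds of \cite{Madry} and \cite{Sherman17} are the best we know of, and both are quadratic when $m,k=\Theta(n)$.

Faster algorithms exist for weaker approximations. The closest to our goal is that of Haeupler, Hershkowitz, Li, Roeyskoe and Saranurak \cite{HHLRS}, who get below $mk$ by representing flows implicitly. For any $\gamma>0$ they achieve time $(m+k)^{1+\gamma}$, with an approximation factor that is a large constant depending on $\gamma$.

\subsection{Outline}
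Our starting point is the main idea of \cite{Sherman13}: a flow need not meet its demands during the optimization, provided the objective includes an upper bound on the cost of repairing it. That bound may be quite crude.

\begin{defn}[Sherman \cite{Sherman13}]
A matrix $R$ is an $\alpha$-congestion-approximator if, for every $b\in\R^n$ summing to zero, the least congestion of a single-commodity flow $f$ with $Bf=b$ lies between $\|Rb\|_\infty$ and $\alpha\|Rb\|_\infty$.
\end{defn}

This method keeps a vector in $\R^m$ for each commodity, so we can only afford it after merging commodities. Two small examples show how far merging goes.

\begin{example}
Suppose every path of an optimal routing contains the vertex $z$. Directing both halves of each path towards $z$ gives a hub flow. So \eqref{problem} is a single-commodity problem with demands $b_z(d)$, however large $k$ is.
\end{example}

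\begin{example}\label{cubic}
Suppose $G$ has degree three and unit capacities. At congestion one, at most three units of flow can touch any vertex. If the total demand is about $n/\log n$, as it may be in an expander, then about that many hubs are needed, and merging saves almost nothing.
\end{example}

The paths in the second example are short. Paths with more than $h=\lceil m^{0.9}\rceil$ edges behave more like the first, since $\tO(m^{0.1})$ random vertices hit all of those in an optimal routing (as in Ullman and Yannakakis \cite{UY}). We do not know how each commodity divides between long and short paths, so we coordinate the two kinds through prices.

\begin{defn}
\emph{Prices} are vectors $\ell\in\R^m_{\geq0}$ and $p\in\R^k_{\geq0}$ with $\ell^\top c+p^\top d=1$. The \emph{net cost} of a routing is $\net(F)=\ell^\top\load(F)-p^\top\val(F)$. A routing is \emph{$W$-bounded} if $\load(F)\leq Wc$ and $\val(F)\leq Wd$.
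\end{defn}

We may assume that $G$ has maximum degree three, so that $n=\Theta(m)$ (appendix \ref{app}), and that $1/\eps$ is an integer, at least $20$. Section \ref{potential} handles the long paths.

\begin{theorem}\label{hubthm}
Given prices and a nonempty vertex set $Y$, one can find in time $\tO(|Y|^5(m+k))$ a $3$-bounded routing $F$ such that $\net(F)\leq\net(F^*)+\eps$ for every $1$-bounded path flow $F^*$ whose paths all meet $Y$.
\end{theorem}

Section \ref{short} handles the short ones.

\begin{theorem}\label{shortthm}
Given prices, one can find in time $\tO((m+k)m^{1-\delta})$, where $\delta=\Omega(\eps/\log^2(1/\eps))$, an $O(\log m)$-bounded path flow $F$ such that $\net(F)\leq\net(F^*)+8\eps$ for every $1$-bounded path flow $F^*$ whose paths have at most $h$ edges.
\end{theorem}

Polylogarithmically many calls to the two theorems give our main result.

\begin{theorem}\label{mainthm}
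For every constant $0<\eps\leq1/4$, there is a randomized algorithm that with high probability routes all demands with congestion at most $(1+\eps)\opt$, in time $O((m+k)m^{1-\delta})$ with $\delta=\Omega(\eps/\log^2(1/\eps))$.
\end{theorem}

\section{Hub Potential}\label{potential}
For each hub $z\in Y$ we keep amounts $x^z\in\R^k_{\geq0}$ and an edge vector $f^z\in\R^m$, with no constraint tying them together. Call the whole collection $u$. Set $\load(u)=\sum_z|f^z|$ and $\val(u)=\sum_zx^z$, and define $\net(u)$ as for routings. Let $\nu(u)$ be the largest of the numbers $0$, $\load(u)_e/c_e-1$ and $\val(u)_i/d_i-1$. Our potential is
\begin{equation}\label{phi}
\Phi(u)=\net(u)+2\nu(u)+2\alpha\sum_{z\in Y}\big\|R\big(b_z(x^z)-Bf^z\big)\big\|_\infty .
\end{equation}
The last term is Sherman's residual penalty. In our setting the demands inside it are variables too, so minimizing $\Phi$ also decides which commodities use which hub. We take $R$ from the following theorem.

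\begin{theorem}[R\"acke, Shah, T\"aubig \cite{RST}; Peng \cite{Peng}]\label{approxthm}
In time $\tO(m)$ one can construct a family $\mathcal S$ of vertex sets, with each vertex in $\tO(1)$ of them, such that the matrix
\[ (Rb)_S=\frac1{c_S}\sum_{v\in S}b_v\qquad(S\in\mathcal S) \]
is an $\alpha$-congestion-approximator with $\alpha=\tO(1)$. Here $c_S$ is the capacity of the cut around $S$. Also, given $b$ summing to zero, a flow with $Bf=b$ and at most twice the least possible congestion can be found in time $\tO(m)$.
\end{theorem}

The potential pays in advance for turning $u$ into a routing.

\begin{lemma}\label{repair}
Given $u$ with $\Phi(u)\leq1$, one can find in time $\tO(|Y|(m+k))$ a $3$-bounded routing $F$ with $\net(F)\leq\Phi(u)$.
\end{lemma}
\begin{proof}
Let $\Pi$ be the last term of \eqref{phi}. Route each residual $b_z(x^z)-Bf^z$ using theorem \ref{approxthm}, and add the result to $f^z$. This makes every $(x^z,f^z)$ a hub flow, and raises the load of each edge $e$ by at most $\Pi c_e$. Since $\ell^\top c\leq1$, we get $\net(F)\leq\net(u)+\Pi\leq\Phi(u)$. Since $p^\top d\leq1$, we have $\net(u)\geq-1-\nu(u)$, and so $\nu(u)+\Pi\leq\Phi(u)+1\leq2$. The routing is $(1+\nu(u)+\Pi)$-bounded.
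\end{proof}

We will minimize both \eqref{problem} and \eqref{phi} by softmax descent, in the following standard form (see \cite{AHK}).

\begin{lemma}\label{descent}
Let $g_1,\ldots,g_J$ map a convex set to vectors with at most $M$ coordinates, each coordinate a convex function. Suppose that, given any probability vectors $\pi_1,\ldots,\pi_J$, we can find a point $u$ with
\[ \sum_j\pi_j^\top g_j(u)\leq\gamma\qquad\text{and}\qquad\|g_j(u)\|_\infty\leq W\ \text{ for all }j. \]
Then with $T=\lceil2(JW/\eps)^2\ln(2M)\rceil$ such steps, and without knowing $\gamma$, we can find $\bar u$ with $\sum_j\max g_j(\bar u)\leq\gamma+\eps$.
\end{lemma}
\begin{proof}
The gradient of $\smax(v)=\ln\sum_ie^{v_i}$ is a probability vector, and
\[ \smax(v+w)\leq\smax(v)+\nabla\smax(v)^\top w+\|w\|_\infty^2/2 . \]
Let $\eta=\eps/(JW^2)$ and start from $v_j=0$. In each step take $\pi_j=\nabla\smax(v_j)$, find $u$, and add $\eta g_j(u)$ to $v_j$. Let $\bar u$ be the average of the points found. By convexity,
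\[ T\eta\sum_j\max g_j(\bar u)\leq\sum_j\smax(v_j)\leq J\ln M+T\eta\gamma+TJ\eta^2W^2/2 . \]
Dividing by $T\eta$ gives the claim.
\end{proof}

We can now deduce theorem \ref{mainthm} from theorems \ref{hubthm} and \ref{shortthm}. By guessing $\opt$ and scaling the capacities, assume $1/(1+\eps)\leq\opt\leq1$ (appendix \ref{app}). A basic optimal solution of the path linear program is a $1$-bounded path flow $F^*$ with $\val(F^*)=d$ that uses at most $m+k$ simple paths. Let $Y$ consist of $\lceil C(n/h)\log m\rceil$ random vertices. With high probability $Y$ meets every path of $F^*$ with more than $h$ edges. Thus $F^*$ is the sum of a flow covered by theorem \ref{hubthm} and a flow covered by theorem \ref{shortthm}.

Apply lemma \ref{descent} to routings, which we average by scaling and concatenating their lists. Take $J=1$, and let $g(F)$ have coordinates $\load(F)_e/c_e-1$ and $1-\val(F)_i/d_i$. Given $\pi$, use the prices $\ell_e=\pi_e/c_e$ and $p_i=\pi_i/d_i$, and let $F$ be the sum of the routings returned by the two theorems. Then $\|g(F)\|_\infty=O(\log m)$, and since $g(F^*)\leq0$,
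\[ \pi^\top g(F)\leq\pi^\top\big(g(F)-g(F^*)\big)=\net(F)-\net(F^*)\leq9\eps . \]
After $O(\log^3m)$ steps we have a routing with load at most $(1+10\eps)c$ and value at least $(1-10\eps)d$. Scale it up to meet the demands. As $|Y|^5=\tO(\sqrt m)$, the total time is $\tO((m+k)m^{1-\delta})$. Dividing $\eps$ by an absolute constant, and halving $\delta$ to absorb the logarithms, gives theorem \ref{mainthm}.

\subsection{Proof of Theorem \ref{hubthm}}
The potential \eqref{phi} is a sum of $J=|Y|+2$ maxima of convex functions. These are $\net(u)$ by itself, the list defining $2\nu(u)$, and for each hub the entries of $\pm2\alpha R(b_z(x^z)-Bf^z)$. We show how to take one step of lemma \ref{descent}.

Let $F^*$ be as in the theorem. Assign each of its paths to one hub on it, and direct both halves towards that hub. This gives a point $u^*=(x^{*z},f^{*z})_z$ with no residual and with $\nu(u^*)=0$, so $\Phi(u^*)\leq\net(F^*)$.

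For given $\pi_j$, the function $\sum_j\pi_j^\top g_j(u)$ has the form
\[ \text{constant}+\sum_{z,e}\big(a_{ze}|f^z_e|+a'_{ze}f^z_e\big)-\sum_zq_z^\top x^z . \]
Its coefficients can be computed in time $\tO(m+k)$ per hub, and its value at $u^*$ is at most $\Phi(u^*)$. We make each term at most its value at $u^*$. For $f^z_e$, take the best of $-c_e$, $0$ and $c_e$. This minimizes the term over $[-c_e,c_e]$, which contains $f^{*z}_e$. It also gives $\|RBf^z\|_\infty\leq1$.

The amounts need more care, because sending every profitable commodity to $z$ could make $Rb_z(x^z)$ very large. Fix $z$, and for $S\in\mathcal S$ let $S^z$ be whichever of $S$ and its complement avoids $z$. Then
\begin{equation}\label{cutform}
|(Rb_z(x))_S|=\frac1{c_S}\sum_i|\{s_i,t_i\}\cap S^z|\,x_i .
\end{equation}
Since $\|Rb_z(x^{*z})\|_\infty\leq1$, the vector $x^{*z}$ satisfies the packing constraints
\[ x_i\leq d_i,\qquad\sum_{i:\ \{s_i,t_i\}\cap S^z\neq\emptyset}x_i\leq c_S\quad(S\in\mathcal S). \]
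The constraint for $S$ involves $x_i$ only if $S$ contains $s_i$, $t_i$ or $z$. So each variable is in at most $\chi=\tO(1)$ constraints.

Starting from $x=0$, go through the commodities with $q_{zi}>0$ in decreasing order of $q_{zi}$, raising each $x_i$ until one of its constraints is tight. When a prefix $I$ of this order has been processed, every member of $I$ is in a tight constraint. The right-hand sides of the tight constraints total at most $\chi\sum_{i\in I}x_i$. Hence $\sum_{i\in I}x^{*z}_i\leq\chi\sum_{i\in I}x_i$ for every prefix, and summation by parts gives $q_z^\top x^{*z}\leq\chi\,q_z^\top x$. We take $x^z=\chi x$. Then $x^z\leq\chi d$, and $\|Rb_z(x^z)\|_\infty\leq2\chi$ by \eqref{cutform}.

This step takes time $\tO(|Y|(m+k))$ and has $W=\tO(|Y|)$. It does not depend on $F^*$, and it achieves $\gamma=\net(F^*)$ for every $F^*$. After $\tO(|Y|^4)$ steps we therefore have $\Phi(\bar u)\leq\net(F^*)+\eps$ for all $F^*$. The empty flow shows that $\Phi(\bar u)\leq\eps$, so lemma \ref{repair} applies and completes the proof.

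\section{Computing Short Flows}\label{short}
We prove theorem \ref{shortthm} by reducing it to the following \emph{blocking problem}. We are given an integer $L=O(m^{0.9})$, integer edge lengths in $[1,2L]$, and at most $k$ \emph{live} vertex pairs. We may \emph{report} a walk of current length at most $(1+2\eps)L$ joining a live pair. After each report, an opponent may delete pairs and increase lengths, keeping them at most $2L$. We must reach a state in which every live pair is at distance greater than $L$.

\begin{theorem}\label{blockthm}
Suppose the number of reports and length increases is guaranteed to total at most $Z$. Then the blocking problem can be solved in time
\[ \tO\big(m^{2-\delta}+(m+k+Z)m^{0.99}\big),\qquad\delta=\Omega(\eps/\log^2(1/\eps)), \]
even if the opponent sees all of our past random choices.
\end{theorem}

The reduction uses exponentially growing penalties, in the manner of Awerbuch, Azar and Plotkin \cite{AAP}.

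\mybox{$\mathtt{ShortFlow}(\ell,p)$:
\begin{itemize}
\item Set $y_e\gets\eps/(mc_e)$, $D\gets\min_ey_e$ and $L\gets(1+1/\eps)h$. From now on, double $y_e$ whenever the load of $e$ reaches a new positive multiple of $c_e/\eps$.
\item While $D\leq\max_ip_i$:
\begin{itemize}
\item Solve the blocking problem with lengths $\min\{2L,\lceil(\ell_e+y_e)h/(\eps D)\rceil\}$. Commodity $i$ is live if it has received less than $d_i$ and $p_i\geq(1+4\eps)D$.
\item On each report, shorten the walk to a simple path, and send flow along it until the commodity has received $d_i$ or some $y_e$ doubles.
\item When the blocking problem is solved, set $D\gets(1+\eps)D$.
\end{itemize}
\end{itemize}}

\begin{proof}[Proof of theorem \ref{shortthm}]
A reported walk uses no edge of length $2L$. Its $(\ell+y)$-length is therefore at most $(1+2\eps)(1+\eps)D\leq(1+4\eps)D\leq p_i$. Doubling $y_e$ raises $c^\top y$ by $c_ey_e$, and happens after $c_e/\eps$ units have crossed $e$ at penalty $y_e$. So at all times
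\[ c^\top y\leq\eps+\eps\,p^\top d\leq2\eps . \]
It follows that each $y_e$ doubles at most $\log_2(2m)$ times, that the output $F$ is $O(\log m)$-bounded, and that we may take $Z=O(m\log m+k)$. There are $O(\log m)$ values of $D$, so theorem \ref{blockthm} gives the running time.

Let $\Delta_i$ be the least final $(\ell+y)$-length of an $s_i$-$t_i$ path with at most $h$ edges, or $\infty$ if there is none. Suppose $p_i\geq(1+6\eps)\Delta_i$, and consider the first $D\geq\Delta_i$. Then $(1+4\eps)D\leq(1+6\eps)\Delta_i\leq p_i$, and the pair stays within distance $L$ throughout that blocking problem. So commodity $i$ has received $d_i$ by its end, all on paths of $\ell$-length at most $(1+6\eps)\Delta_i$. Every other commodity contributes at most zero to $\net(F)$. In both cases the contribution is at most $d_i(6\eps p_i-(p_i-\Delta_i)_+)$, so
\[ \net(F)\leq6\eps-\sum_id_i(p_i-\Delta_i)_+ . \]
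On the other hand, $\net(F^*)+y^\top\load(F^*)\geq-\sum_id_i(p_i-\Delta_i)_+$, and $y^\top\load(F^*)\leq2\eps$.
\end{proof}

It remains to prove theorem \ref{blockthm}. We write $\dist$ for the current distance and $\Ball(v,\varrho)$ for the current closed ball. Distances only grow, so balls only shrink. We need two known data structures for graphs with polynomially bounded positive integer lengths.

\begin{theorem}[Even, Shiloach \cite{ES}; King \cite{King}]\label{esthm}
A shortest path tree from one source, up to distance $O(L)$, can be maintained under edge deletions and length increases in total time $\tO(mL)$, plus $\tO(1)$ per update.
\end{theorem}

\begin{theorem}[Haeupler, Long, Saranurak \cite{HLS}]\label{crudethm}
For some absolute constant $\kappa\geq1$, there is a deterministic data structure for undirected graphs with the following costs. It is built in time $O(m^{1.01})$ and handles the change of an edge in time $O(m^{0.01})$. Given $u$ and $v$, it returns an estimate between $\dist(u,v)$ and $\kappa\dist(u,v)$ in time $O(m^{0.01})$. On request it returns a $u$-$v$ walk of length at most $\kappa\dist(u,v)$, in time $O(m^{0.01})$ per edge.
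\end{theorem}

We fix the parameters
\[ \Lambda=\frac{16\kappa^2}{\eps},\quad\rho=\frac L\Lambda,\quad\theta=\frac{\eps}{40\ln\Lambda},\quad\tau=1+\Big\lceil\frac{8\ln\Lambda}{\theta}\Big\rceil,\quad\Gamma=m^{0.98},\quad r=m^{0.01/\tau}. \]
Note that $\Lambda$, $\theta$ and $\tau$ depend only on $\eps$. A vertex $v$ is \emph{fat} if $|\Ball(v,2\rho)|>\Gamma$, and \emph{lean} otherwise. A lean vertex stays lean. Each high-probability claim below concerns fresh random choices, conditioned on the entire past, and there are polynomially many such claims.

\subsection{Walks Through Fat Vertices}
A few balls cover all the fat vertices. We find exact shortest paths to such a ball, and cross it using the crude paths of theorem \ref{crudethm}, which is affordable because the ball is small compared with $L$. The shrinking set $K$ below is a simple version of the robust cores of Bernstein, Probst Gutenberg and Saranurak \cite{BGS}.

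\mybox{$\mathtt{ClearFat}$: repeat for $\lceil4n/\Gamma\rceil$ rounds.
\begin{itemize}
\item Sample $\lceil C(n/\Gamma)\log m\rceil$ vertices $z$. Store those sets $A=\Ball(z,4\rho)$ that have more than $\Gamma$ vertices.
\item For each stored $A$, set $K\gets A$ and go through the pairs $(s,t)$. While the pair is live and $\dist(s,K)+\dist(t,K)\leq(1+\eps)L$:
\begin{itemize}
\item Let $s',t'\in K$ be closest to $s,t$. Sample $\lceil C\log m\rceil$ vertices of $A$. Call a sample \emph{near} a vertex if their estimated distance is at most $8\kappa\rho$.
\item If some sample $a$ is near both $s'$ and $t'$, report a walk through $s,s',a,t',t$.
\item Otherwise one of $s',t'$ is near at most half of the samples. Remove it from $K$.
\end{itemize}
\end{itemize}}

\begin{lemma}\label{fatlemma}
$\mathtt{ClearFat}$ makes only valid reports and takes time $\tO((m+k+Z)m^{0.94})$. From the moment it ends, no live pair is joined by a walk of length at most $(1+\eps)L$ that contains a fat vertex.
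\end{lemma}
\begin{proof}
The two crude walks in a report have total length at most $16\kappa^2\rho=\eps L$, so the report is valid. It has $O(L)$ edges and costs $O(m^{0.91})$ to produce. Over all rounds there are $\tO(m^{0.04})$ sets $A$. For each we use theorem \ref{esthm}, with an extra source joined to $K$. We also scan the pairs once and make at most $n$ removals. This costs $\tO(m^{1.9}+k+Z)$ per set, which gives the time bound.

When a round starts, any two vertices of $A$ are within distance $8\rho$. A sample that is not near $v$ is now farther than $8\rho$ from $v$. So by a Chernoff bound, whenever $v$ is removed, at least a quarter of $A$ has left $\Ball(v,8\rho)$ during the current round.

Suppose a walk as in the lemma exists at some later time, with fat vertex $v$. Then at the start of every round $v$ was fat, so some sampled $z$ lay in $\Ball(v,2\rho)$. Its set $A$ contained $\Ball(v,2\rho)$ and was stored. The loop for this set and this pair could only end after $v$ had been removed from $K$. Hence $\Ball(v,8\rho)$ lost more than $\Gamma/4$ vertices in every round, and more than $n$ in all, which is impossible.
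\end{proof}

\subsection{Walks Through Lean Vertices}
We next use landmarks, as in the distance oracles of Agarwal and Godfrey \cite{AG}. Their observation is that a shortest path either passes close to a landmark or is covered by a few small balls. Sending the flow \emph{through} the landmarks would overload them, as example \ref{cubic} shows. We use them only to obtain lower bounds that prune a search, as Goldberg and Harrelson \cite{GH} do.

This stage also works in rounds. Let $\dist_j$ be the distance at the start of round $j$. At that time we sample $\lceil C(n/r)\log m\rceil$ new landmarks and run Dijkstra's algorithm from each, at cost $\tO(m^2/r)$. Let $z_j(v)$ be the new landmark closest to $v$, at distance $\sigma_j(v)$. With high probability, at most $r$ vertices are strictly closer to $v$ than $z_j(v)$. During round $j$ we use
\[ \sigma(v)=\max_{j'\leq j}\sigma_{j'}(v),\qquad\lb(a,v)=\max_{j'\leq j}\big(\dist_{j'}(a,z_{j'}(v))-\sigma_{j'}(v)\big). \]
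Both can be evaluated in time $O(j)$, and neither decreases from one round to the next. By the triangle inequality, throughout round $j$,
\begin{equation}\label{lbeq}
\dist_j(a,v)-2\sigma(v)\leq\lb(a,v)\leq\dist(a,v).
\end{equation}
Since balls only shrink, the set $N(v)=\{u:\dist(v,u)<\sigma(v)\}$ always has at most $r$ vertices.

\begin{defn}
A \emph{leg} $(a,b,\beta)$ consists of two vertices and a \emph{budget} $\beta$. Write $\mu(\xi)=\min(\xi,\beta-\xi)$. A \emph{split} of the leg is a vertex $v$ and a multiple $\xi$ of $\theta\rho$ in $[\rho,\beta-\rho]$ such that
\[ \sigma(v)\leq\theta\mu(\xi),\qquad\lb(a,v)\leq\xi+\theta\rho,\qquad\lb(b,v)\leq\beta-\xi . \]
Its \emph{children} are the legs $(a,v,\xi+3\theta\mu(\xi))$ and $(v,b,\beta-\xi+3\theta\mu(\xi))$. The \emph{waypoint set} $U_j(a,b,\beta)$ consists of the vertices that occur in some split during round $j$.
\end{defn}

For a fixed leg, the waypoint sets are nested: $U_1\supseteq U_2\supseteq\cdots$. If the current set is large, we can find a random member quickly and cut the leg there. If it is small, we will see that the leg can be searched quickly.

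\mybox{$\mathtt{Plan}(a,b,\beta)$, in round $j$:
\begin{itemize}
\item Draw $\lceil C(n/\Gamma)\log m\rceil$ independent uniform vertices.
\item If none is in $U_j(a,b,\beta)$, return the leg as a leaf.
\item Otherwise let $v$ be the first one that is, and let $(v,\xi)$ be its split with least $\xi$. Return a node labeled $(v,\xi)$, with subtrees given by calling $\mathtt{Plan}$ on the two children.
\end{itemize}}

A \emph{plan} for the pair $(s,t)$ is a labeled tree that $\mathtt{Plan}(s,t,L)$ can return. It is \emph{trivial} if it is a single leaf. With high probability, every leaf we generate has $|U_j|\leq\Gamma$.

\begin{lemma}\label{planlemma}
A plan has at most $2\Lambda$ leaves. Their budgets lie in $[\rho,L]$ and sum to at most $(1+\eps)L$. If a nontrivial plan can be returned in round $j$, then each of its leaves $(a,b,\beta)$ has $\dist_j(a,b)\leq\beta$.
\end{lemma}
\begin{proof}
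Consider a split, and let $\mu=\mu(\xi)\in[\rho,\beta/2]$. The children have budgets $\beta_1=(1+3\theta)\mu\leq2\beta/3$ and $\beta_2=\beta-(1-3\theta)\mu\leq\beta$, both at least $\rho$. Let $\psi(\beta)=\beta(\beta/\rho)^{20\theta}$. Since $(1+3\theta)(2/3)^{20\theta}\leq e^{-5\theta}\leq1-3\theta$,
\[ \psi(\beta_1)+\psi(\beta_2)\leq(\beta/\rho)^{20\theta}\big((1-3\theta)\mu+\beta_2\big)=\psi(\beta). \]
So after any number of splits, the budgets sum to at most $\psi(L)=e^{\eps/2}L\leq(1+\eps)L$. Each is at least $\rho$, which bounds their number. The last claim follows from \eqref{lbeq} and the definition of a split, because $\theta\rho+2\sigma(v)\leq3\theta\mu$.
\end{proof}

\mybox{$\mathtt{Search}(a,b,\beta)$, in round $j$:
\begin{itemize}
\item Compute $\Ball(b,2\rho)$.
\item Run Dijkstra's algorithm from $a$ with the current lengths. When $v$ is extracted with label $\zeta$, scan its edges only if $\zeta\leq\beta$ and one of the following holds:
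\begin{itemize}
\item[(i)] $\zeta<2\rho$, or $v\in\Ball(b,2\rho)$, or $v\in U_j(a,b,\beta)$;
\item[(ii)] $2\rho\leq\zeta\leq\beta-2\rho$ and $\sigma(v)>\theta\mu(\zeta)/2$.
\end{itemize}
\item If $b$ gets a label at most $\beta$, return the path found. Otherwise fail.
\end{itemize}}

\begin{lemma}\label{searchlemma}
Let $\beta\leq L$. Then $\mathtt{Search}(a,b,\beta)$ succeeds if and only if $\dist(a,b)\leq\beta$. If $a$ and $b$ are lean and $|U_j(a,b,\beta)|\leq\Gamma$, it visits $O(m^{0.99})$ vertices.
\end{lemma}
\begin{proof}
Success clearly implies $\dist(a,b)\leq\beta$. Conversely, suppose $\dist(a,b)\leq\beta$, let $v$ lie on a shortest $a$-$b$ path, and let $\zeta=\dist(a,v)$. By induction along the path, it suffices to show that (i) or (ii) holds. If (i) fails, then $2\rho\leq\zeta\leq\beta-2\rho$. Round $\zeta$ down to a multiple $\xi$ of $\theta\rho$. Then $\xi\in[\rho,\beta-\rho]$ and $\mu(\xi)\geq\mu(\zeta)/2$. By \eqref{lbeq}, $\lb(a,v)\leq\xi+\theta\rho$ and $\lb(b,v)\leq\beta-\xi$. As $(v,\xi)$ is not a split, we must have $\sigma(v)>\theta\mu(\xi)$, and (ii) holds.

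At most $3\Gamma$ scanned vertices satisfy (i), and $a$ is one of them. Let $v$ be any other scanned vertex. Consider the part of its path in the Dijkstra tree that comes after the last vertex satisfying (i). Every vertex there satisfies (ii). Let $v_1$ be the first of them, and let $v_{i+1}$ be the first vertex after $v_i$ that is outside $N(v_i)$. This ends at some $v_q$ with $v\in N(v_q)$.

The labels of these vertices satisfy $\zeta_{i+1}\geq\zeta_i+\sigma(v_i)>\zeta_i+\theta\mu(\zeta_i)/2$. Each step thus raises $\ln(\zeta/(\beta-\zeta))$ by at least $\ln(1+\theta/2)\geq\theta/4$. That quantity lies between $-\ln\Lambda$ and $\ln\Lambda$, so $q\leq\tau$. As degrees are at most three, there are at most $9\Gamma$ choices for $v_1$, at most $3r$ for each later $v_i$, and at most $r$ for $v$. The total is at most $9\Gamma\tau(3r)^\tau=O(m^{0.99})$. Every other visited vertex is in $\Ball(b,2\rho)$, or adjacent to that ball or to a scanned vertex.
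\end{proof}

A plan is \emph{broken} if one of its leaves currently has $\dist(a,b)>\beta$. Plans break because the landmark distances go stale during a round. When that has happened to most of a pair's plans, the pair waits for the next round. Let
\[ Q=\big(4(\Lambda/\theta)(1+\ln n)\big)^{2\Lambda}=\tO(1). \]

\mybox{$\mathtt{ClearLean}$: repeat for $\lfloor2Q\rfloor+1$ rounds.
\begin{itemize}
\item Sample new landmarks and compute their distances.
\item For each pair $(s,t)$ with $s$ and $t$ lean, while the pair is live:
\begin{itemize}
\item Draw a batch of $\lceil C\log m\rceil$ independent plans, and run $\mathtt{Search}$ on all their leaves.
\item If some plan is not broken, join its paths and report the resulting walk.
\item Otherwise go on to the next pair.
\end{itemize}
\end{itemize}}

The bound on the number of rounds is in the spirit of path-counting arguments for blocking flows \cite{Cohen,HHS}. We cannot count paths here, and use the nesting of the waypoint sets instead.

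\begin{lemma}\label{leanlemma}
Run after $\mathtt{ClearFat}$, the procedure $\mathtt{ClearLean}$ makes only valid reports and takes time $\tO(m^2/r+(k+Z)m^{0.99})$. When it ends, every live pair is at distance greater than $L$.
\end{lemma}
\begin{proof}
Reports are valid by lemma \ref{planlemma}. By the same lemma, the leaf endpoints of a nontrivial plan lie on an $s$-$t$ walk that had length at most $(1+\eps)L$ at the start of the round. They are therefore lean, by lemma \ref{fatlemma}. The endpoints $s$ and $t$ of a trivial plan are tested directly, in time $\tO(\Gamma)$ by a truncated search. So lemma \ref{searchlemma} bounds the cost of a batch by $\tO(m^{0.99})$. Each batch either produces a report or ends a pair's turn in the round, so there are $Z+\tO(k)$ batches. Adding the cost of the landmarks gives the time bound.

Suppose that at the end $(s,t)$ is live and $\dist(s,t)\leq L$. Then $s$ and $t$ were lean in every round, by lemma \ref{fatlemma}, and the trivial plan was never broken. Let $\Pr_j$ be the distribution of $\mathtt{Plan}(s,t,L)$ in round $j$, which does not change within the round. Let $\mathcal D_j$ be the set of plans in its support that were broken when the pair's turn ended. A whole batch was broken at that moment, so with high probability $\Pr_j(\mathcal D_j)\geq1/2$. A broken plan stays broken, and by lemma \ref{planlemma} it cannot be returned in a later round. The sets $\mathcal D_j$ are therefore disjoint, and
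\begin{equation}\label{count}
Q<\sum_j\Pr\nolimits_j(\mathcal D_j)\leq\sum_P\max_j\Pr\nolimits_j(P),
\end{equation}
where $P$ ranges over all plans.

To bound the right side, fix a leg, and let $\omega(v)$ be the largest value of $1/|U_j|$ over the rounds with $v\in U_j$, or zero if there are none. List the vertices in decreasing order of the last round in which they belong to $U_j$. The sets are nested, so any $U_j$ containing the $i$th vertex contains the first $i$. That vertex thus has $\omega\leq1/i$, and
\[ \sum_v\omega(v)\leq1+\ln n . \]
In round $j$, $\mathtt{Plan}$ picks any given member of $U_j$ with probability at most $1/|U_j|$. So $\max_j\Pr_j(P)$ is at most the product, over the internal nodes of $P$, of $\omega(v)$ for that node's leg and vertex.

Now fix the shape of $P$. The leg of a node is determined by the labels of its ancestors, and there are at most $\Lambda/\theta$ values of $\xi$. Summing over labels from the bottom of the tree upwards, each internal node contributes a factor of at most $(\Lambda/\theta)(1+\ln n)$. There are fewer than $2\Lambda$ internal nodes and at most $4^{2\Lambda}$ shapes. So the right side of \eqref{count} is at most $Q$, a contradiction.
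\end{proof}

Lemmas \ref{fatlemma} and \ref{leanlemma} prove theorem \ref{blockthm}, with $\delta=0.01/\tau=\Omega(\eps/\log^2(1/\eps))$.

\section{Final Remarks}
Theorem \ref{mainthm} improves on both $\tO(mk)$ and $\tO((m+k)n)$ when $k$ and $n$ exceed $m^{1-\delta}$. That is the range in which those bounds are close to quadratic in $m$. It gives no improvement for dense graphs or for few commodities. We have not tried to optimize the constants, or the factor $(\log m)^{O(1/\eps)}$ that comes from the number of rounds.

We do not obtain time $(m+k)^{1+o(1)}$, and whether that is possible remains open. The only step whose exponent approaches two as $\eps$ shrinks is the computation of the landmark distances. Some loss of this kind may be inherent in the blocking problem. It includes approximating the distances between $k$ given pairs, for which Dalirrooyfard, Jin, Vassilevska Williams and Wein \cite{DJVW} prove conditional lower bounds against combinatorial algorithms. We know of no such bound for the flow problem itself.

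\appendix
\section{Preparing the Input and Reading the Output}\label{app}
To reduce degrees, replace each vertex by a path with one node for each incident edge. Give the new edges capacity $\sum_ec_e$, and place the vertex's terminals on any one node. Every unit of flow on a new edge also uses an original edge at that vertex, so the new edges are no more congested than the worst original edge. Thus $\opt$ is unchanged, and contracting the paths maps routings back to $G$.

The value $\opt$ lies in a polynomial range. We try each power $\lambda$ of $1+\eps$ in that range, multiplying the capacities by $\lambda$. Theorems \ref{hubthm} and \ref{shortthm} and their running times hold whether or not the guess is right. We discard any run that delivers nothing to some commodity, scale the others to just meet the demands, and keep the one of least congestion under the original capacities.

Finally, here is how to extract one commodity from a hub flow $(x,f)$ at $z$. Cancel the cycles of $f$ once, in time $\tO(m)$ \cite{ST}. This increases no $|f_e|$, and leaves an acyclic flow whose only sink is $z$. Push $x_i$ units from $s_i$ to $z$ in topological order, dividing them at each vertex in proportion to the outgoing flow. Do the same from $t_i$, and subtract. The result is an $s_i$-$t_i$ flow of value $x_i$, found in time $O(m)$. The pushes from all terminals sum to the acyclic flow, so together the commodities put at most $|f_e|$ on each edge.
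\end{document}
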